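# Dixmier Traces, the Macaev Norm and the Growth of Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Voiculescu's quasicentral modulus for the Macaev ideal, evaluated on the generators of a group in the regular representation, equals the exponential growth rate. The proof uses a weight whose Dixmier trace is a density along random geodesics. We also show that subexponential growth is equivalent to Monod's fixed-point property for cones, and to supramenability of the direct square. As an application, we compute Voiculescu's perturbation entropy for all ergodic non-singular automorphisms of a non-atomic standard probability space.

## 1 Introduction

The quasicentral modulus arose in perturbation theory as the obstruction to diagonalising operators modulo a normed ideal. For small ideals it behaves like a volume, while for the Macaev ideal it behaves like an entropy [18, 22]. The Macaev norm is $\|X\|_{\infty,1}=\sum_{k\ge1}s_k(X)/k$, where $s_k(X)$ are the singular values of $X$. For a finite family $\mathbf T=(T_a)$ of bounded operators on a separable Hilbert space, the modulus is
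$$
k_\infty^-(\mathbf T)=\inf\ \liminf_{m\to\infty}\ \max_a\|[A_m,T_a]\|_{\infty,1}.
$$
The infimum runs over sequences of finite rank operators $0\le A_m\le1$ converging strongly to $1$. Requiring the sequence to increase gives the same number [18].

Let $\Gamma$ be a group with a finite symmetric generating set $S$, let $B_n$ be the ball of radius $n$, and let $\lambda$ be the left regular representation. The growth rate is
$$
v(\Gamma,S)=\lim_{n\to\infty}\frac1n\log|B_n|.
$$
Following Rosenblatt [16], $\Gamma$ is *supramenable* if every non-empty subset has measure one for some invariant finitely additive measure with values in $[0,\infty]$. Voiculescu [18, 21] proved that
$$
v(\Gamma,S)=0\quad\Longrightarrow\quad k_\infty^-(\lambda(S))=0\quad\Longrightarrow\quad\Gamma\text{ is supramenable},\tag{1.1}
$$
and left the converses open; see [21, 22]. He also showed that the modulus is positive if $\Gamma$ carries a finitely supported random walk of positive entropy [20]. Okayasu computed the modulus for free groups [14] and estimated it for hyperbolic groups [15]. We determine it for every group.

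**Theorem 1.1.** *For every group $\Gamma$ with a finite symmetric generating set $S$,*
$$
k_\infty^-(\lambda(S))=v(\Gamma,S).
$$

A second condition known to lie between subexponential growth and supramenability is Monod's *fixed-point property for cones* [13], which has its roots in work of Jenkins [9]. We use the following characterisation, proved in [13]. For bounded $f\ge0$, let $\ell_\infty(\Gamma,f)$ be the space of functions whose modulus is dominated by a finite sum of translates of $f$. The property holds if and only if, for every non-zero bounded $f\ge0$, there is a positive invariant linear functional $I$ on $\ell_\infty(\Gamma,f)$ with $I(f)=1$. It was left open in [13] whether the property forces subexponential growth, and whether it passes to direct products. The next theorem answers both questions positively for finitely generated groups.

**Theorem 1.2.** *For a finitely generated group $\Gamma$, the following are equivalent:*

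1. *$\Gamma$ has subexponential growth;*
2. *$k_\infty^-(\lambda(S))=0$;*
3. *$\Gamma$ has the fixed-point property for cones;*
4. *$\Gamma\times\Gamma$ is supramenable.*

Two old problems ask whether supramenability implies subexponential growth, and whether it passes to direct products; see [10, 16] and [23, Chapter 12]. We do not resolve these in general. Theorem 1.2 shows that for finitely generated groups they are the same problem, and in Section 5 we answer the first for branch groups.

Our method has a parallel in the Dixmier trace formula for the density of states,
$$
\mathrm{Tr}_\omega(f(H)M_w)=\int f\,d\nu_H,\qquad w(x)=\frac1{1+|B(x_0,d(x_0,x))|}.\tag{1.2}
$$
A Euclidean version was proved in [1], and Hekkelman and McDonald [8] obtained (1.2) on open manifolds. Their idea is to use a weight with two features: its commutators are of trace class after smoothing, and its Dixmier trace computes a density. They secure the first feature by a condition that forces subexponential growth.

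Under exponential growth we take as our weight the probability that a random geodesic visits a given point. We then split this weight according to the next step of the geodesic. The individual commutators need not be of trace class, but their sum has rank one. The Dixmier traces of the pieces are again densities, now divided by the growth rate. The following operator-theoretic statement isolates the mechanism.

**Theorem 1.3.** *Let $\mathbf T=(T_a)$ be a finite family of bounded operators and let $h,p>0$. Let $Y_{a,n}$, $n\ge0$, be trace class operators and put $W_a=\sum_nY_{a,n}$. Assume that*

1. *$\|Y_{a,n}\|\le e^{-hn+o(n)}$;*
2. *$\sum_a\limsup_{n}\frac1n\sum_{j<n}\|Y_{a,j}\|_1\le p$;*
3. *$\sum_a[T_a,W_a]$ is of trace class and has trace $1$.*

*Then $k_\infty^-(\mathbf T)\ge h/p$.*

We also apply this to dynamics. Let $\theta$ be an invertible non-singular transformation of a standard probability space $(\Omega,\mu)$. Let $U$ be its unitary Koopman operator, so that $UM_\varphi U^*=M_{\varphi\circ\theta}$. Voiculescu's *perturbation entropy* [19, 22] is
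$$
H_P(\theta)=\sup k_\infty^-(U,M_{\varphi_1},\dots,M_{\varphi_r}),
$$
the supremum being over finite families of measurable functions with finitely many values. For ergodic measure-preserving $\theta$, he bounded $H_P$ above and below by universal multiples of the Kolmogorov–Sinai entropy. For Bernoulli shifts he proved proportionality, with an undetermined constant. It was not known whether $H_P$ is a non-trivial invariant in the absence of an invariant probability measure [22].

**Theorem 1.4.** *Let $\theta$ be ergodic and $\mu$ non-atomic. If $\theta$ preserves a probability measure equivalent to $\mu$, then $H_P(\theta)$ equals the Kolmogorov–Sinai entropy of that measure. Otherwise $H_P(\theta)=\infty$.*

## 2 Preliminaries

### 2.1 Operator theory

We refer to [11] for the following facts. For compact $W$, put $\sigma_N(W)=\sum_{k\le N}s_k(W)$. This is a unitarily invariant norm, bounded by both $\|W\|_1$ and $N\|W\|$. Write
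$$
\mathrm{Tr}^+(W)=\limsup_{N\to\infty}\frac{\sigma_N(W)}{\log N}.
$$
If $W\ge0$ and the quotient converges to a finite limit, this limit equals $\mathrm{Tr}_\omega(W)$ for every Dixmier trace.

Let $X\ne0$ have finite rank. Then
$$
\|X\|_{\infty,1}\le\|X\|(1+\log\operatorname{rank}X).\tag{2.1}
$$
If $\sigma_N(W)\le c\sum_{k\le N}1/k$ for all $N$, summation by parts gives
$$
|\mathrm{Tr}(XW)|\le\sum_ks_k(X)s_k(W)\le c\|X\|_{\infty,1}.\tag{2.2}
$$

### 2.2 Preliminaries on groups

We use the left-invariant word metric $d$. Order $S$, and represent each element of $\Gamma$ by its lexicographically least geodesic word. Let $\mathcal L_n$ be the set of these words of length $n$, and let $\mathcal L=\bigcup_n\mathcal L_n$.

Every subword of a word in $\mathcal L$ is in $\mathcal L$, so $|\mathcal L_n|$ is submultiplicative. If $v=v(\Gamma,S)>0$, Fekete's lemma gives
$$
e^{vn}\le|\mathcal L_n|\le e^{vn+o(n)}.\tag{2.3}
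$$

The next lemma refines Lyons' theorem [12] that the tree $\mathcal L$ has branching number $e^v$, which rests on an argument of Furstenberg [6].

**Lemma 2.1.** *Suppose that $v>0$. There are a random sequence $(x_n)_{n\ge1}$ in $S$ and a probability vector $(p_a)_{a\in S}$ such that $Z_n=x_1\cdots x_n$ takes at most $e^{vn+o(n)}$ values and*
$$
\max_g\mathbb P(Z_n=g)\le e^{-vn+o(n)},\qquad\frac1n\sum_{j=1}^n\mathbb P(x_j=a)\to p_a.
$$

*Proof.* Let $X\subset S^{\mathbb N}$ be the subshift of sequences all of whose subwords lie in $\mathcal L$. Let $c_m\le|\mathcal L_m|$ be the number of its words of length $m$.

By compactness, for each $m$ there is $M$ with the following property: a word of length $m$ that extends by $M$ letters within $\mathcal L$ occurs in $X$. Hence $|\mathcal L_{km+M}|\le c_m^k|S|^M$ for all $k$. By (2.3), $c_m\ge e^{vm}$, so $X$ has topological entropy $v$.

Every subshift has an ergodic measure of maximal entropy. Let $\mu$ be one for $X$, and put $p_a=\mu(x_1=a)$. By the Shannon–McMillan–Breiman and Egorov theorems, the measures of cylinders satisfy
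$$
-\tfrac1n\log\mu[x_1\cdots x_n]\to v
$$
uniformly on some set $E$ of positive measure. Take $\mathbb P=\mu(\,\cdot\mid E)$.

Distinct words of $\mathcal L$ represent distinct elements, which gives both assertions about $Z_n$. The last assertion follows from Birkhoff's theorem and dominated convergence. ∎

## 3 Proof of Theorem 1.3

We first establish the counterpart of (1.2).

**Proposition 3.1.** *Let $h>0$, let $Y_n$ be trace class operators with $\|Y_n\|\le e^{-hn+o(n)}$, and let $W=\sum_{n\ge0}Y_n$. Then*
$$
\mathrm{Tr}^+(W)\le\frac1h\limsup_{n\to\infty}\frac1n\sum_{j<n}\|Y_j\|_1.
$$
*If moreover $Y_n\ge0$ and $\operatorname{rank}Y_n\le e^{hn+o(n)}$, then*
$$
\mathrm{Tr}_\omega(W)=\frac1h\lim_{n\to\infty}\frac1n\sum_{j<n}\mathrm{Tr}(Y_j),
$$
*provided that this limit exists and is finite.*

*Proof.* Fix $0<\varepsilon<h$ and put $n=\lceil\log N/(h-\varepsilon)\rceil$. Then
$$
\sigma_N(W)\le\sum_{j<n}\|Y_j\|_1+N\sum_{j\ge n}\|Y_j\|.
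$$
The last term is bounded independently of $N$. Dividing by $\log N$ and letting $N\to\infty$, then $\varepsilon\to0$, proves the inequality.

For the second statement, put $n=\lfloor\log N/(h+\varepsilon)\rfloor$. Let $P$ project onto the sum of the ranges of $Y_0,\dots,Y_{n-1}$. For large $N$ its rank is at most $N$, so
$$
\sigma_N(W)\ge\mathrm{Tr}(PW)\ge\sum_{j<n}\mathrm{Tr}(Y_j).
$$
This is the matching lower bound. ∎

The next lemma is a form of Voiculescu's duality criterion [18]. Okayasu [14] also combined that criterion with invariant measures on subshifts. We include a proof because the constant matters.

**Lemma 3.2.** *Let $W_a$ be compact operators, and suppose that $\rho=\sum_a[T_a,W_a]$ is of trace class. If $k_\infty^-(\mathbf T)$ and all $\mathrm{Tr}^+(W_a)$ are finite, then*
$$
|\mathrm{Tr}\rho|\le k_\infty^-(\mathbf T)\sum_a\mathrm{Tr}^+(W_a).
$$

*Proof.* Take $c_a>\mathrm{Tr}^+(W_a)$. Choose $N_0$ such that $\sigma_N(W_a)\le c_a\log N$ for $N\ge N_0$. Truncate the singular value expansion to write $W_a=F_a+W_a'$, with $F_a$ of finite rank and $\|W_a'\|\le c_a/N_0$. Then $\sigma_N(W'_a)\le c_a\sum_{k\le N}1/k$ for every $N$.

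Let $0\le A_m\le1$ have finite rank and converge strongly to $1$. By (2.2),
$$
|\mathrm{Tr}(A_m\rho)|=\Big|\sum_a\mathrm{Tr}([A_m,T_a]W_a)\Big|\le\sum_ac_a\|[A_m,T_a]\|_{\infty,1}+\sum_a|\mathrm{Tr}([A_m,T_a]F_a)|.
$$
The commutators tend strongly to zero, so the last sum tends to zero. The left side tends to $|\mathrm{Tr}\rho|$. Now take the infimum over $(A_m)$ and over the $c_a$. ∎

Under the hypotheses of Theorem 1.3, Proposition 3.1 gives $\sum_a\mathrm{Tr}^+(W_a)\le p/h$. If $k_\infty^-(\mathbf T)$ is finite, Lemma 3.2 yields $1\le k_\infty^-(\mathbf T)\,p/h$. Otherwise there is nothing to show. This proves Theorem 1.3.

## 4 Groups of exponential growth

*Proof of Theorem 1.1.* Define unitaries on $\ell_2(\Gamma)$ by $T_a\delta_g=\delta_{ga}$. Inversion conjugates $T_a$ to $\lambda(a^{-1})$, so we may work with $\mathbf T=(T_a)_{a\in S}$.

The upper bound is known [14, 18], and we recall its proof. Let $A_m$ be multiplication by $\max(0,1-|g|/m)$. The commutator $[A_m,T_a]$ has norm at most $1/m$ and rank at most $|B_{m+1}|$. By (2.1), $k_\infty^-(\mathbf T)\le v$.

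Suppose that $v>0$, and take the process of Lemma 2.1, with $Z_0=e$. Let $\rho_{a,n}$ be multiplication by
$$
g\mapsto\mathbb P(Z_n=g,\ x_{n+1}=a),
$$
and let $\rho_n=\sum_a\rho_{a,n}$. Then $\sum_aT_a\rho_{a,n}T_a^*=\rho_{n+1}$. With $Y_{a,n}=-\rho_{a,n}T_a^*$, this becomes
$$
\sum_a[T_a,Y_{a,n}]=\rho_n-\rho_{n+1}.
$$
Summing in operator norm gives $\sum_a[T_a,W_a]=\rho_0$, a rank one projection. Moreover,
$$
\|Y_{a,n}\|\le e^{-vn+o(n)},\qquad\|Y_{a,n}\|_1=\mathbb P(x_{n+1}=a).
$$
Theorem 1.3 applies with $h=v$ and $p=\sum_ap_a=1$. ∎

**Remark 4.1.** For the weights $w_a(g)=\sum_n\mathbb P(Z_n=g,\ x_{n+1}=a)$, Proposition 3.1 gives the exact formula
$$
\mathrm{Tr}_\omega(M_{w_a})=p_a/v.
$$
The frequency of a generator along the geodesic thus plays the part of the density of states in (1.2).

The same weights, tilted exponentially, obstruct invariant functionals.

**Proposition 4.2.** *A finitely generated group has the fixed-point property for cones if and only if it has subexponential growth.*

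*Proof.* By inversion, we may use right translations throughout.

Suppose that $v>0$ and fix $1<\beta<e^v$. By Lemma 2.1, the functions
$$
f_a(g)=\sum_{n\ge0}\beta^n\,\mathbb P(Z_n=g,\ x_{n+1}=a),\qquad f=\sum_af_a
$$
are bounded. They satisfy
$$
f(g)=\delta_e(g)+\beta\sum_af_a(ga^{-1}).
$$
Each term belongs to $\ell_\infty(\Gamma,f)$. Any positive invariant functional $I$ therefore satisfies $I(f)\ge\beta\sum_aI(f_a)=\beta I(f)$. This excludes $I(f)=1$.

The converse is known [9, 13], and the argument is short. If $v=0$, the sum $J_n(\varphi)=\sum_g\varphi(g)e^{-|g|/n}$ converges for bounded $\varphi$. Translating $\varphi\ge0$ by $b$ changes $J_n(\varphi)$ by a factor between $e^{-|b|/n}$ and $e^{|b|/n}$. Hence $J_n(\varphi)/J_n(f)$ is bounded for $\varphi\in\ell_\infty(\Gamma,f)$. Its limit along a free ultrafilter is the required functional. ∎

This proves the equivalence of conditions 1–3 in Theorem 1.2. If $\Gamma$ has subexponential growth, so does $\Gamma\times\Gamma$, which is then supramenable [16]. It remains to show that condition 4 implies condition 1.

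## 5 Supramenability of products

Suppose that the infinite rooted binary tree admits an injective Lipschitz map into a group, with image $A$. Passing to the left child and to the right child defines two injections $A\to A$ with disjoint images. Each is a right translation on each of finitely many pieces. No right-invariant measure can give $A$ mass one, so the group is not supramenable; compare [10]. The following result therefore completes the proof of Theorem 1.2.

**Theorem 5.1.** *If $\Gamma_1$ and $\Gamma_2$ are finitely generated groups of exponential growth, then the binary tree has a bi-Lipschitz embedding into $\Gamma_1\times\Gamma_2$.*

Such trees were previously found in non-amenable groups [3] and in solvable groups of exponential growth [5]. The difficulty in general is that the geodesic tree may have long stretches without branching. We let each factor branch while the other crosses such a stretch.

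### 5.1 From unpredictable paths to trees

The hypothesis of the next lemma is exponential decay of the predictability profile of Benjamini, Pemantle and Peres [2]. The conclusion is a metric analogue of Schulman's tree codes [17].

**Lemma 5.2.** *Let $\omega_1,\omega_2,\dots$ be independent fair bits. Let $Z_t=Z(\omega_1\cdots\omega_t)$ be a path with uniformly bounded steps in a finitely generated group. Suppose that there are $C\ge1$ and $c>0$ such that*
$$
\mathbb P(Z_{t+k}=z\mid\omega_1,\dots,\omega_t)\le Ce^{-ck}\qquad\text{for all }t,k,z.\tag{5.1}
$$
*Then the binary tree has a bi-Lipschitz embedding into the group.*

*Proof.* Let $b=|B_1|$, so that $|B_k|\le b^k$. Group the bits into blocks of a fixed large length, called labels. With time counted in labels, we may replace the right side of (5.1) by $(24b)^{-k}$.

Given a word $\eta$ of labels and a labelling of the edges of a binary tree, put
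$$
\psi(x)=Z(\eta\text{ followed by the labels on the path from the root to }x).
$$
These maps are uniformly Lipschitz. For every $\eta$ and $n$, we construct a random labelling of the tree of depth $n$ with two properties.

- (a) If distinct vertices $x,y$ lie at distances $k,k'$ from their last common ancestor, then $d(\psi(x),\psi(y))>\max(k,k')$.
- (b) The labels leading to any vertex of depth $k$ have a law bounded by $2^k$ times the uniform law.

The case $n=0$ is trivial. For the inductive step, choose independent uniform labels $a_0,a_1$ on the two root edges. Label the two subtrees independently, using the laws already constructed for $\eta a_0$ and $\eta a_1$. At this stage (b) holds with $2^{k-1}$ for $k\ge1$. Property (a) can fail only for pairs whose last common ancestor is the root.

For such a pair, $\psi(x)$ and $\psi(y)$ are independent. If the larger depth is $k$, the failure probability is at most $2^kb^k(24b)^{-k}=12^{-k}$. There are at most $4^k$ such pairs, so the total failure probability is at most $\sum_{k\ge1}3^{-k}=1/2$. Conditioning on no failure gives (a) and (b).

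By (a), $\psi$ shrinks tree distances by at most a factor $2$. Take $\eta$ empty and let $n\to\infty$ along a diagonal subsequence. ∎

### 5.2 Trees that branch at most levels

We regularise the geodesic tree by a pigeonhole argument familiar from fractal geometry; see, for example, [4].

**Lemma 5.3.** *Let $\Gamma$ have exponential growth. There are $L\ge1$, a set $D\subset\{1,2,\dots\}$ and a map $\phi$ from finite binary words to $\Gamma$ such that:*

- *$\phi(\emptyset)=e$, and appending one bit changes $\phi$ by distance at most $L$;*
- *$|D\cap[1,n]|\le n/24$ for all $n$;*
- *words of equal length that differ at a position outside $D$ have different images.*

*Proof.* By (2.3), we can choose $L$ so that $b=|\mathcal L_L|$ satisfies
$$
e^{vL}/(1+\log_2b)\ge b^{47/48}.
$$
Consider the tree of prefixes of words in $\mathcal L_{NL}$, with one level for every $L$ letters. It has at least $e^{vLN}$ leaves, and every vertex has at most $b$ children.

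For $i=N,N-1,\dots,1$, classify the remaining vertices of level $i-1$ by the integer part of $\log_2$ of their number of remaining children. Keep only the class carrying the most leaves, together with its ancestors and descendants. This does not alter the numbers of children at deeper levels. At least $b^{47N/48}$ leaves survive.

For each $i$, either all surviving vertices of level $i-1$ have one child, or all have at least two. Let $D_0$ be the set of $i$ of the first kind. There are at most $b^{N-|D_0|}$ leaves, so $|D_0|\le N/48$.

Choose $m\in[0,N]$ maximising $|D_0\cap[1,m]|-m/24$. The maximum is non-negative, so $m\le N/2$. By maximality,
$$
|D_0\cap(m,m+n]|\le n/24\qquad(n\le N-m).
$$
Take the subtree below a vertex of level $m$ and translate its root to $e$. At each vertex assign the bits $0,1$ to children, using distinct children whenever possible. This gives the required data to depth $\lfloor N/2\rfloor$. A diagonal argument as $N\to\infty$ finishes the proof. ∎

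Call positions outside $D$ *live*. Call $l\ge0$ *safe* if
$$
|D\cap(j,l]|\le(l-j)/2\qquad\text{for all }0\le j\le l.
$$
Every positive safe level is live. An interval $(l,l']$ between consecutive safe levels is a *gap* if $l'-l\ge2$.

The function $l-2|D\cap[1,l]|$ starts at zero, has steps $\pm1$, and is at least $11l/12$. Each of its record times is safe. So at most $l/12$ levels in $[1,l]$ are unsafe. A gap of length $r$ contains $r-1\ge r/2$ unsafe levels. Consequently,
$$
\text{the gaps below a safe level }l\text{ have total length at most }l/6.\tag{5.2}
$$

### 5.3 Proof of Theorem 5.1

Apply Lemma 5.3 to $\Gamma_i$, obtaining $\phi_i$ and $D_i$ for $i=1,2$. We keep two stacks of binary words. If stack $i$ contains $u_1,\dots,u_m$, with $u_m$ on top, the position in $\Gamma_i$ is
$$
\phi_i(u_1)\cdots\phi_i(u_m).
$$
Live positions, safe levels and gaps for a word on stack $i$ refer to $D_i$.

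A *move* either appends a bit to the top word of one stack or deletes the last bit of that word. If move number $t$ appends a bit, that bit is $\omega_t$. Empty words are opened and discarded without using a move. The position $Z_t\in\Gamma_1\times\Gamma_2$ after $t$ moves has bounded steps.

We specify the moves by a recursive procedure $R_i(r)$, where $1\le r\le\infty$. Its task is to append $r$ bits to the word initially on top of the other stack, called its *client*. It opens an empty word $u$ on stack $i$. It then repeats the following *cycle* until the client has received $r$ bits.

1. Let $l=|u|$ and let $l'$ be the next safe level. If $l'=l+1$, append a bit to $u$. Otherwise run $R_{3-i}(l'-l)$ with client $u$. This leaves a new word on stack $3-i$, which we call a *leftover*.
2. If any leftover lies above the client, delete one bit from the top leftover, discarding it if it becomes empty. Otherwise append a bit to the client.

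The order of the moves does not depend on the values of the bits.

**Lemma 5.4.** *For finite $r$, the procedure $R_i(r)$ ends after at most $6r$ moves. Its net effect is to lengthen the client by $r$ and to leave one word $u$, with $r\le|u|\le2r$, on stack $i$. Furthermore:*

- *(a) after its first $s$ moves, $u$ has at least $s/4$ live bits;*
- *(b) its last $s$ moves append at least $s/8-1$ live bits to $u$.*

*Proof.* We use induction on $r$. Suppose that $n$ cycles have been completed and the run has not ended. Let $l'$ be the next safe level, and let $g\le l'/6$ be the total length of the gaps below $l'$.

By induction, the leftovers produced so far have total length at most $2g$. Hence $n\le r-1+2g$, and
$$
l'\le n+1+g\le r+3g\le r+l'/2.
$$
Thus $l'\le2r$. The next gap, if there is one, has length at most $r/3$, so the induction hypothesis applies to it.

Each cycle lengthens $u$, so the run ends with $|u|\le2r$. There are at least $r$ cycles, so $|u|\ge r$. The last move appends to the client, so no leftovers remain. By (5.2), the cycles that bring $u$ to a safe level $l'$ take at most $2l'+6(l'/6)=3l'$ moves. This gives the bound $6r$.

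For (a), suppose that move $s$ belongs to the cycle ending at level $l'$. Then $s\le3l'$. After this move $|u|\ge5l'/6$, by (5.2). The number of live bits is at least $\frac{23}{24}\cdot\frac56\cdot\frac s3\ge\frac s4$.

For (b), suppose that the last $s$ moves meet $m$ cycles. All leftovers produced in these cycles are deleted in their second steps. Their gaps therefore have total length at most $m$, and $s\le2m+6m$. Each of the last $m-1$ cycles appends a bit at a safe, hence live, position of $u$. ∎

Now run $R_1(\infty)$, with an initially empty client. All the runs it calls are finite, so the process is well defined.

**Lemma 5.5.** *Let $t'<t$ and $k=t-t'$. At time $t$, some word on one of the stacks contains at least $(k-21)/138$ live bits appended after time $t'$.*

*Proof.* Let $N$ be the largest number of such bits in a single word. The runs occupy time intervals that are nested or disjoint. Take the innermost run $Q$ containing all the moves $t'+1,\dots,t$, and let $u$ be its word.

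By minimality, $[t',t]$ contains a boundary of a cycle of $Q$. The moves therefore split into three parts, any of which may be empty:

- a proper final part of a cycle, with $k_1$ moves;
- a sequence of complete cycles, with $k_2$ moves;
- a proper initial part of a cycle, with $k_3$ moves.

If $k_3\ge2$, the third part is the beginning of a run called by $Q$. Its word is present at time $t$, and Lemma 5.4(a) gives $N\ge k_3/4$. In all cases $k_3\le4N+4$.

A cycle that lengthens $u$ by $a$ takes at most $7a$ moves. The complete cycles thus lengthen $u$ by at least $k_2/7$. They end at a safe level, so at least half of the added bits are live. No bit of $u$ is deleted during $Q$. Hence $k_2\le14N$.

If $k_1\ge2$, the first $k_1-1$ moves are the last moves of a run called by $Q$. By Lemma 5.4(b), they append at least $(k_1-1)/8-1$ live bits to its word. This word is a leftover of $Q$, so only the second steps of $Q$ can shorten it. At most $k_2+1$ of these occur in the time interval. Therefore
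$$
N\ge(k_1-1)/8-k_2-2,
$$
and in all cases $k_1\le120N+17$.

Adding the three estimates gives $k\le138N+21$. ∎

Condition on all bits except the $N$ bits just found. They occur in one word only. By Lemma 5.3, different values of these bits give different images of that word, and hence different values of $Z_t$. Consequently,
$$
\mathbb P(Z_t=z\mid\omega_1,\dots,\omega_{t'})\le2^{-(t-t'-21)/138}.
$$
Lemma 5.2 now proves Theorem 5.1, and with it Theorem 1.2.

**Corollary 5.6.** *A finitely generated branch group is supramenable if and only if it has subexponential growth.*

*Proof.* The rigid stabiliser of the first level has finite index and is isomorphic to $K^m$ for some $m\ge2$. The group $K$ is finitely generated. If the branch group has exponential growth, so does $K$. Theorem 5.1 then gives an injective Lipschitz image of the binary tree in $K\times K$, hence in the whole group. The other direction holds for all groups [16]. ∎

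## 6 Voiculescu's perturbation entropy

For a finite measurable partition $\mathcal P$ of $\Omega$, write $\mathcal P^n=\bigvee_{j=0}^{n-1}\theta^{-j}\mathcal P$. Both lower bounds in Theorem 1.4 come from the following lemma.

**Lemma 6.1.** *Let $h>0$. Suppose that $\nu=\mu(\,\cdot\mid E)$, where $\mu(E)>0$, satisfies*
$$
\max_{C\in\mathcal P^n}\nu(C)\le e^{-hn+o(n)}.
$$
*Then $H_P(\theta)\ge h$.*

*Proof.* Let $\mathcal P$ have $q$ cells, and let $V$ multiply by a different $q$-th root of unity on each cell. Put
$$
\mathcal E(\rho)=\frac1q\sum_{j=0}^{q-1}V^j\rho V^{-j}=\sum_{C\in\mathcal P}M_{\chi_C}\rho M_{\chi_C}.
$$
Let $\rho_0$ be the projection onto $\chi_E$, and define $\rho_{n+1}=U^*\mathcal E(\rho_n)U$. By induction,
$$
U^n\rho_nU^{-n}=\sum_{C\in\mathcal P^n}M_{\chi_C}\rho_0M_{\chi_C}.
$$
Thus $\rho_n$ is positive, has trace one, and has norm $\max_C\nu(C)$.

For $t>0$, consider the family $(T_0,\dots,T_{q-1})=(U,tV,\dots,tV^{q-1})$. Set
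$$
Y_{0,n}=U^*\mathcal E(\rho_n),\qquad Y_{j,n}=-(qt)^{-1}\rho_nV^{-j}\quad(1\le j<q).
$$
Then
$$
\sum_j[T_j,Y_{j,n}]=\big(\mathcal E(\rho_n)-\rho_{n+1}\big)+\big(\rho_n-\mathcal E(\rho_n)\big)=\rho_n-\rho_{n+1}.
$$
Theorem 1.3 applies with $p=1+1/t$, so $H_P(\theta)\ge h/(1+1/t)$. Let $t\to\infty$. ∎

*Proof of Theorem 1.4.* Replacing $\mu$ by an equivalent measure conjugates all the operators involved by a single unitary. So $H_P$ depends only on the measure class.

*The measure-preserving case.* Suppose that $\mu$ is invariant, with entropy $h(\theta)$. For every finite $\mathcal P$, the Shannon–McMillan–Breiman and Egorov theorems give the hypothesis of Lemma 6.1 with $h=h(\theta,\mathcal P)$, whenever this number is positive. Hence $H_P(\theta)\ge h(\theta)$.

For the reverse inequality, assume that $h(\theta)<\infty$ and fix $\varphi_1,\dots,\varphi_r$. Choose increasing finite partitions $\mathcal P_m$ that generate the $\sigma$-algebra, with every $\varphi_i$ constant on the cells of $\mathcal P_1$.

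For each $m$ there are $n\ge m$ and at most $e^{n(h(\theta)+1/m)}$ cells of $\mathcal P_m^n$ whose union has measure at least $1-1/m$. Let $Q$ project onto the span of their indicators, and put
$$
A_m=\frac1n\sum_{j=0}^{n-1}U^{-j}QU^j.
$$
If $\varphi$ is constant on the cells of $\mathcal P_m$ and $0\le j<n$, then $\varphi\circ\theta^j$ is constant on the cells of $\mathcal P_m^n$. It follows that
$$
[A_m,M_\varphi]=0,\qquad\|A_m\varphi-\varphi\|_2\le m^{-1/2}\|\varphi\|_\infty.
$$
In particular $A_m\to1$ strongly. Finally,
$$
UA_mU^*-A_m=\frac1n\big(UQU^*-U^{1-n}QU^{n-1}\big)
$$
has norm at most $1/n$ and rank at most $2e^{n(h(\theta)+1/m)}$. By (2.1), $k_\infty^-(U,M_{\varphi_1},\dots,M_{\varphi_r})\le h(\theta)$.

*The remaining case.* Suppose that there is no equivalent invariant probability measure. By the theorem of Hajian and Kakutani [7], some set $F$ of positive measure has infinitely many pairwise disjoint translates. Along an orbit, the numbers of visits to two fixed translates up to time $n$ differ by $O(1)$. So almost every orbit visits $F$ with frequency zero.

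Put $F_0=\emptyset$ and $F_j=\bigcup_{|i|\le j}\theta^iF$ for $j\ge1$. By ergodicity, these sets exhaust $\Omega$ up to a null set. Egorov's theorem gives a set $E$ of positive measure and integers $0=N_0<N_1<\cdots$ such that
$$
\#\{0\le i<n:\theta^ix\in F_j\}\le n/2\qquad(x\in E,\ n\ge N_j).
$$

Fix $q\ge2$, and let $x,x'$ be independent with law $\nu=\mu(\,\cdot\mid E)$. Since $\mu$ is non-atomic and $\theta$ is ergodic, the points $\theta^ix,\theta^ix'$, $i\ge0$, are almost surely all distinct. We can therefore choose a finite partition of $F_{j+1}\setminus F_j$ so fine that, outside an event of probability $2^{-j-1}q^{-N_{j+1}}$, no cell contains two of the points $\theta^ix,\theta^ix'$ with $i<N_{j+1}$.

Colour all the cells, for all $j$, independently and uniformly with $q$ colours. Let $\mathcal P$ be the partition of $\Omega$ by colour.

Let $N_j\le n<N_{j+1}$. At least $n/2$ of the points $\theta^ix$, $i<n$, lie outside $F_j$. Except on an event of probability at most $q^{-n}$, each of these is alone in its cell among the $2n$ points $\theta^ix,\theta^ix'$, $i<n$. In that case the two orbits have the same first $n$ colours with probability at most $q^{-n/2}$. Averaging over colourings, we obtain
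$$
\mathbb E\sum_{C\in\mathcal P^n}\nu(C)^2\le2q^{-n/2}.
$$
Hence some colouring satisfies $\sum_nq^{n/3}\sum_{C\in\mathcal P^n}\nu(C)^2<\infty$. For this colouring, $\max_{C\in\mathcal P^n}\nu(C)=O(q^{-n/6})$. Lemma 6.1 gives $H_P(\theta)\ge\frac16\log q$, and $q$ was arbitrary. ∎
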